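\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tors}{tors}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Embeddings and complexity without curvature bounds]{Spectral embeddings and the complexity of Riemannian manifolds without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v$ be the volume of a closed $n$-dimensional Riemannian manifold, measured in units of its injectivity radius. With no assumption on the curvature, we show that the first $C v\log^n(2+v)$ eigenfunctions of the Laplace operator define a map with small fibers and a left homotopy inverse. We also show that the manifold is a homotopy retract of a complex with $C v\log^n(2+v)$ simplices. The second bound is optimal in every dimension. It comes from rounding an embedding by kernels at random, and the same method replaces the factor $\exp(C\sqrt{\log v})$ in Gromov's systolic estimate of Betti numbers by $\log^n v$. On the universal cover, the method shows that the $L^2$-Betti numbers, the Euler characteristic and the homology growth of a closed aspherical manifold are at most $C h^n\Vol$, where $h$ is the volume entropy of an arbitrary metric.
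\end{abstract}

\maketitle

\section{Introduction}

\subsection{Representing a manifold by finitely many numbers}

The Eigenmaps and Diffusion Maps algorithms \cite{BN,CL} describe a data set by the values of a few eigenfunctions of a Laplace operator. On a closed Riemannian manifold $M$ with $-\Delta\phi_k=\lambda_k\phi_k$, their model is the map
\begin{equation}\label{eq:FN}
F_N(x):=\bigl(e^{-\lambda_1t}\phi_1(x),\dots,e^{-\lambda_Nt}\phi_N(x)\bigr).
\end{equation}
B\'erard, Besson and Gallot \cite{BBG} showed that $N=\infty$ gives an embedding. Portegies \cite{Po} and Bates \cite{Ba} proved that a finite $N$ is enough, and bounded it in terms of the dimension, the volume, the injectivity radius and a lower bound on the Ricci curvature. In \cite{Po} the embedding is moreover almost isometric after normalization, and there is a parallel result for heat kernels based at finitely many points. Later work extends the theory to singular spaces, again with a lower Ricci bound \cite{AHPT}.

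\subsection{Is a curvature bound needed?}

In \cite{Po,Ba} the curvature enters through the harmonic radius of Anderson and Cheeger \cite{AC}, below which the metric is nearly Euclidean. A metric may bend sharply on very small scales without becoming any harder to describe on the scale of its injectivity radius $\iota$. One would therefore like to measure the cost of representing $M$ by the single number
\[
v:=\frac{\Vol(M)}{\iota^n}.
\]
There are two natural versions of this question. How many eigenfunctions resolve $M$ at the scale $\iota$? And how large must a combinatorial model be to carry the topology of $M$?

\subsection{How many simplices does one need?}

The second version has a long history. By Croke's volume estimate \cite{Cr}, $M$ is covered by $Cv$ small balls. Without a curvature bound these balls may overlap heavily, and a direct count of the simplices in the nerve only gives a power of $v$.

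Gromov \cite[\S 6.4]{Gr83} developed a more efficient covering argument for the closely related systolic problem, in which $M$ is aspherical and $\iota$ is replaced by the length of the shortest noncontractible loop. It bounds the Betti numbers by
\begin{equation}\label{eq:Gromov}
C\,v\exp\bigl(C\sqrt{\log(2+v)}\bigr).
\end{equation}
See \cite{Gr96,Sab} for further systolic results and \cite{Ch} for the injectivity radius. For the real simplicial volume, Gromov obtained the better bound $Cv\log^n(2+v)$ by a smoothing technique. Smoothing produces cycles with fractional coefficients, and these do not control Betti numbers. Arithmetic hyperbolic manifolds show that the factor $\log^n v$ cannot be lowered. To our knowledge, the gap between this factor and the one in (\ref{eq:Gromov}) has remained open for $n\ge3$.

\subsection{Further results on the universal cover}

The same difference between real and integer coefficients appears when no injectivity radius is prescribed. Gromov \cite{Gr82} bounded the simplicial volume by $Ch^n\Vol(M)$, where $h$ is the volume entropy. Besson, Courtois and Gallot \cite{BCG} recast this in terms of equivariant maps from the universal cover to the unit sphere of $L^2$, which are relatives of the heat kernel embedding.

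For aspherical $M$, Sauer \cite{Sa09} followed a strategy of Gromov \cite{Gr99} to bound the $L^2$-Betti numbers by the volume, assuming a lower Ricci bound. Building on work of Guth \cite{Gu}, Sauer \cite{Sa16} and Braun and Sauer \cite{BS} bounded homology growth and $L^2$-Betti numbers by the volume, assuming an upper bound on the volumes of unit balls in the universal cover. We do not know of an earlier bound for these invariants in terms of the entropy.

\subsection{A scale that replaces the harmonic radius}

Our arguments take place at the scale $\iota/\log(2+v)$. The manifold need not look Euclidean there. The point is that a kernel which decays exponentially at this scale gains a large power of $v$ over a distance $\iota$, and this outweighs all possible overlaps.

We pass from kernels to integers by random rounding. Consider the map $x\mapsto(e^{-\beta d(x,q)})_q$, where $q$ runs through a net. We divide each coordinate by an independent exponential random variable and label $x$ by the largest coordinate. This device comes from the theory of algorithms \cite{BNS,MPX}, and our Lemma \ref{le:round} is a variant of an estimate of Miller, Peng, Vladu and Xu \cite{MPVX}. What we add is its use to produce integral cycles and small complexes. It may be viewed as an integral form of Gromov's smoothing.

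\subsection{Summary of main results}

All constants below depend only on $n$.

In Theorem \ref{th:eig} we show that $Cv\log^n(2+v)$ eigenfunctions separate points whose distance is a fixed small fraction of $\iota$, and that $F_N$ then has a left homotopy inverse. We do not prove that $F_N$ is an immersion, and we have no estimate of its local dilatation. In these respects the conclusion is weaker than that of \cite{Po}. For heat kernels we do obtain a smooth embedding: by Theorem \ref{th:heat}, for every metric and every time, $2n+1$ kernels based at almost any points suffice.

Theorem \ref{th:complex} states that $M$ is a homotopy retract of a complex with at most $Cv\log^n(2+v)$ simplices. In particular, over any field $\F$,
\[
\sum_k b_k(M;\F)+\sum_k\log|\tors H_k(M;\Z)|\le C\,v\log^n(2+v).
\]
Theorem \ref{th:sys} gives the bound on Betti numbers in Gromov's systolic setting. Proposition \ref{pr:sharp} shows that the number of simplices is optimal in every dimension, and that the bounds on Betti numbers are optimal in every even dimension.

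Theorem \ref{th:cover} bounds the integral foliated simplicial volume of an aspherical manifold by means of any equ\-i\-variant map to the sphere in $L^2$. As a consequence (Corollary \ref{co:entropy}), every metric on a closed oriented aspherical manifold satisfies
\[
|\chi(M)|\le\sum_k b_k^{(2)}(M)\le C\,h^n\Vol(M),
\]
and the same bound holds for the growth of mod $p$ homology and of torsion in towers of covers.

Section \ref{se:back} collects the results that we quote, and Section \ref{se:est} contains the basic estimates. We treat heat kernels and eigenfunctions in Section \ref{se:emb}, simplicial complexes in Section \ref{se:complex}, and the universal cover in Section \ref{se:cover}.

\section{Some background and notation}\label{se:back}

Throughout, $M$ is a smooth, closed, connected Riemannian manifold of dimension $n\ge2$ with injectivity radius $\iota$, and $v=\Vol(M)/\iota^n$. The letters $C$ and $c$ denote positive constants that depend only on $n$ and may change between occurrences. The eigenfunctions $\phi_k$ are orthonormal in $L^2(M)$, with $0=\lambda_0<\lambda_1\le\dots$, and the heat kernel is
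\[
K(x,t;y)=\sum_{k\ge0}e^{-\lambda_kt}\phi_k(x)\phi_k(y).
\]

\subsection{Small balls}

Croke \cite{Cr} proved, without any curvature assumption, that every smooth domain $U$ in a ball of radius $\iota/2$ satisfies $\Vol_{n-1}(\partial U)\ge c\Vol(U)^{(n-1)/n}$, and that
\begin{equation}\label{eq:Croke}
\Vol B_r(x)\ge c\,r^n\qquad(0<r\le\iota/2).
\end{equation}

\subsection{Simplices}

For every sufficiently small $s>0$, the manifold has a triangulation $T$ such that
\begin{equation}\label{eq:tri}
\text{all simplices have diameter at most $s$, and there are at most $C\Vol(M)s^{-n}$ of them.}
\end{equation}
This follows by rescaling from the existence of uniformly thick triangulations of manifolds with bounded geometry \cite{BDG}. How small $s$ must be depends on the metric. This will do no harm, because $s$ cancels from our estimates.

Two maps into $M$ whose pointwise distance is less than $\iota$ are homotopic along geodesics. We also need the following standard construction.

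\begin{Lemma}\label{le:cone}
Let $\iota=1$, and let $P$ be a finite simplicial complex of dimension at most $n$. Suppose its vertices are mapped to $M$ so that the endpoints of each edge are at distance at most $D<1/n$. Then this map extends to a continuous map $P\to M$ that sends each simplex to within distance $nD$ of the image of one of its vertices.
\end{Lemma}

\begin{proof}
Order the vertices. Map the simplex $p_0<\dots<p_k$ by joining the image of $p_0$ to the image of the opposite face with minimizing geodesics. By induction, the image of that face lies within distance $kD<1$ of the image of $p_0$. The geodesics are thus unique and vary continuously, and the definitions agree on common faces.
\end{proof}

\subsection{Integral fundamental cycles}

Let $M$ be oriented. The integral simplicial volume $\|M\|_\Z$ is the least value of $\sum|a_j|$ over singular fundamental cycles $\sum a_j\sigma_j$ with $a_j\in\Z$. By Poincar\'e duality \cite{Sa16,FLPS}, for every field $\F$ and every $k$,
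\begin{equation}\label{eq:PD}
b_k(M;\F)+\log|\tors H_k(M;\Z)|\le C\|M\|_\Z .
\end{equation}

Let $\Gamma=\pi_1(M)$ act on a standard probability space $\Omega$, preserving the measure. A parametrized fundamental cycle is a cycle $\sum f_j\otimes\sigma_j$ in $L^\infty(\Omega;\Z)\otimes_{\Z\Gamma}C_n(\tilde M;\Z)$ that is homologous to an ordinary fundamental cycle with constant coefficients. The integral foliated simplicial volume $\|M\|_{\mathcal F}$ is the infimum of $\sum\int_\Omega|f_j|$ over all such actions and cycles. By a theorem of Gromov and Schmidt \cite{Gr99,Sc}, the $L^2$-Betti numbers of the universal cover satisfy
\begin{equation}\label{eq:Schmidt}
\sum_k b_k^{(2)}(M)\le C\|M\|_{\mathcal F}.
\end{equation}

\section{Some estimates}\label{se:est}

\subsection{Heat kernel decay and eigenvalue growth}

Let $\iota=1$. By Cheeger's inequality, Croke's isoperimetric inequality implies that the first Dirichlet eigenvalue of a domain $U$ in a ball of radius $1/2$ is at least $c\Vol(U)^{-2/n}$. By \cite[Theorem 15.14]{Gri}, this Faber--Krahn inequality gives
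\begin{equation}\label{eq:Gauss}
K(x,t;y)\le C\,t^{-n/2}\exp\left[-\frac{d(x,y)^2}{5t}\right]\qquad(0<t\le1).
\end{equation}
Integrating over the diagonal at time $1/\lambda$, we obtain
\begin{equation}\label{eq:count}
\#\{k:\lambda_k\le\lambda\}\le e\sum_ke^{-\lambda_k/\lambda}\le C\,v\,\lambda^{n/2}\qquad(\lambda\ge1).
\end{equation}

\subsection{Random rounding}

Let $Q$ be a countable set, and let $E_q$, $q\in Q$, be independent exponential random variables of mean one. A \emph{weight} is a summable function $p:Q\to[0,\infty)$ that is not identically zero. Almost surely there is a unique index $q$ that minimizes $E_q/p_q$. We call it the \emph{label} of $p$.

We use the same variables $E_q$ for all weights. The next lemma says that weights which are close to each other then have few different labels.

\begin{Lemma}\label{le:round}
Let $a\le b$ be weights, and set
\[
\theta:=\frac{\sum_q(b_q-a_q)}{\sum_q a_q},\qquad \tau:=\min_q\frac{E_q}{a_q},\qquad S:=\{q:E_q\le\tau b_q\}.
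\]
Then $S$ contains the label of every weight $p$ with $a\le p\le b$, and
\begin{equation}\label{eq:moment}
\E\binom{|S|-1}{k}\le\theta^k\qquad(k=0,1,2,\dots).
\end{equation}
In particular, $n+1$ given weights between $a$ and $b$ have pairwise different labels with probability at most $\theta^n$.
\end{Lemma}

\begin{proof}
If $q$ is the label of $p$, then $E_q/b_q\le E_q/p_q\le\tau$, so $q\in S$.

The variable $\tau$ is exponential with rate $A:=\sum a_q$, so that $\E\tau^k=k!/A^k$. Condition on $\tau$ and on the index $q_*\in S$ at which the minimum is attained. The remaining $E_q$ are then independent, each conditioned to exceed $\tau a_q$. Since the exponential distribution has no memory, $q\ne q_*$ belongs to $S$ with conditional probability
\[
1-e^{-\tau(b_q-a_q)}\le\tau(b_q-a_q).
\]
The conditional expectation of the number of $k$-element subsets of $S\setminus\{q_*\}$ is therefore at most $(\tau A\theta)^k/k!$. Taking the expectation in $\tau$ gives (\ref{eq:moment}). The last statement is the case $k=n$.
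\end{proof}

\section{Embedding with heat kernels and eigenfunctions}\label{se:emb}

\subsection{Heat kernels}

Greene and Wu \cite{GW} embedded every noncompact manifold in $\R^{2n+1}$ by harmonic functions. On a closed manifold, heat kernels achieve the same dimension. The proof combines Whitney's dimension count with a unique continuation argument of Lin \cite{Li}.

\begin{Theorem}\label{th:heat}
Let $t>0$ and $m=2n+1$. For almost every $(q_1,\dots,q_m)\in M^m$, the map
\[
G(x):=\bigl(K(x,t;q_1),\dots,K(x,t;q_m)\bigr)
\]
is a smooth embedding of $M$ into $\R^{2n+1}$.
\end{Theorem}

\begin{proof}
Let $Z$ be the space of pairs $z=(x,y)$ of distinct points, or the space of unit tangent vectors $z=(x,\xi)$. Accordingly, set $H(z,q)=K(x,t;q)-K(y,t;q)$ or $H(z,q)=\partial_\xi K(x,t;q)$. In both cases $\dim Z\le2n$. It is enough to show that for almost every $(q_i)$ no $z$ satisfies $H(z,q_i)=0$ for all $i$.

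Fix $z$. Then $H(z,\cdot)=\sum c_ke^{-\lambda_kt}\phi_k$, where the $c_k$ grow at most polynomially. They are not all zero, because the span of the eigenfunctions is dense in $C^1(M)$. The function
\[
u(q,s):=\sum_kc_ke^{-\lambda_kt}\cosh(\sqrt{\lambda_k}\,s)\,\phi_k(q)
\]
is harmonic on $M\times\R$, is even in $s$, and satisfies $\partial_s^{2j}u(\cdot,0)=(-\Delta)^jH(z,\cdot)$. If $H(z,\cdot)$ vanished to infinite order at a point, then so would $u$, and Aronszajn's theorem \cite{Ar} would give $u\equiv0$. So $H(z,\cdot)$ has finite order of vanishing everywhere.

It follows that the zero set of $H$ is covered by countably many hypersurfaces, each given in a chart by an equation $\partial_q^\alpha H=0$ whose gradient in $q$ does not vanish. Hence the set of $(z,q_1,\dots,q_m)$ with $H(z,q_i)=0$ for all $i$ is covered by countably many submanifolds of codimension $m$. Their dimension is at most $2n+mn-m<mn$, so their projections to $M^m$ have measure zero.
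\end{proof}

\subsection{Eigenfunctions}

\begin{Theorem}\label{th:eig}
There are constants $A$ and $C$, depending only on $n$, with the following property. Let $0<\epsilon\le1$, and set $\ell:=\log(2+v\epsilon^{-n})$ and $t:=\epsilon^2\iota^2/(A\ell)$. If $N\ge C\,v\,\epsilon^{-n}\ell^n$, then the map (\ref{eq:FN}) satisfies
\begin{equation}\label{eq:sep}
|F_N(x)-F_N(y)|^2\ge\frac1{\Vol(M)}\qquad\text{whenever }d(x,y)\ge\epsilon\iota .
\end{equation}
If $\epsilon\le1/(2n)$, there is in addition a continuous map $\psi:F_N(M)\to M$ such that $\psi\circ F_N$ is homotopic to the identity.
\end{Theorem}

\begin{proof}
We rescale so that $\iota=1$ and $\Vol(M)=v$.

\textbf{Step 1: Separate distant points.}
We have $t^{-n/2}\le(A\ell)^{n/2}e^\ell/v$ and $\ell\ge\log2$. With the constant $C$ of (\ref{eq:Gauss}), we can therefore fix $A=A(n)$ so large that $2t\le1$ and
\[
C\,t^{-n/2}e^{-A\ell/10}\le\frac1{8v}.
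\]
Then $K(x,2t;y)\le1/(8v)$ if $d(x,y)\ge\epsilon$. On the other hand, $K(x,2t;x)\ge\phi_0^2=1/v$. Consequently,
\[
\sum_{k\ge1}e^{-2\lambda_kt}\bigl(\phi_k(x)-\phi_k(y)\bigr)^2=K(x,2t;x)+K(y,2t;y)-2K(x,2t;y)\ge\frac7{4v}.
\]

\textbf{Step 2: Truncate.}
Set $\lambda:=A\ell/t=A^2\ell^2/\epsilon^2$. For every $x$,
\[
\sum_{\lambda_k>\lambda}e^{-2\lambda_kt}\phi_k(x)^2\le e^{-\lambda t}K(x,t;x)\le\frac1{8v}.
\]
The terms with $\lambda_k>\lambda$ thus contribute at most $1/(2v)$ to the sum in Step 1. By (\ref{eq:count}), there are at most $Cv\epsilon^{-n}\ell^n$ other terms. This proves (\ref{eq:sep}).

\textbf{Step 3: Map back.}
The compact set $F_N(M)$ has Hausdorff dimension at most $n$, and hence covering dimension at most $n$. Choose a finite cover by nonempty relatively open sets $U_i$ of diameter less than $v^{-1/2}/2$, with multiplicity at most $n+1$. Choose $x_i\in F_N^{-1}(U_i)$. By (\ref{eq:sep}), $d(x_i,x_j)<\epsilon$ whenever $U_i$ meets $U_j$, and $d(x,x_i)<\epsilon$ whenever $F_N(x)\in U_i$.

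A partition of unity maps $F_N(M)$ to the nerve of the cover, and Lemma \ref{le:cone} maps the nerve to $M$. The composition $\psi$ satisfies $d(\psi F_N(x),x)\le(n+1)\epsilon<1$.
\end{proof}

Apart from the logarithm, the dependence on $v$ is optimal. On a flat torus with one long side and $n-1$ sides of length $2$, the first $cv$ eigenfunctions depend only on the long coordinate.

\section{Rounding to a simplicial complex}\label{se:complex}

\subsection{Manifolds with a lower bound on the injectivity radius}

\begin{Theorem}\label{th:complex}
There is a simplicial complex $P$ of dimension at most $n$ with at most $Cv\log^n(2+v)$ simplices, together with maps $f:M\to P$ and $\psi:P\to M$ such that $\psi\circ f$ is homotopic to the identity. If $M$ is oriented, then also
\[
\|M\|_\Z\le C\,v\log^n(2+v).
\]
\end{Theorem}

The proof has three steps. In Step 1 we label the vertices of a very fine triangulation by nearby points of a net. In Step 2 we show that a ball of radius about $1/\log(2+v)$ sees only a bounded number of labels on average, which bounds the size of $P$. In Step 3 we construct $\psi$.

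\begin{proof}
We rescale so that $\iota=1$.

\textbf{Step 1: Choose the scale and the labels.}
Set $\rho:=1/(10n)$, and let $Q\subset M$ be a maximal $\rho$-separated set. The balls of radius $\rho/2$ around its points are disjoint, so $m:=|Q|\le Cv$ by (\ref{eq:Croke}). Define
\[
\beta:=\frac2\rho\log(8m)\le C\log(2+v),\qquad \eta:=\frac1\beta\le\frac\rho2 .
\]
Let $T$ be a triangulation as in (\ref{eq:tri}), with $s\le\eta/2$. To each $x\in M$ we attach the weight
\[
p(x)_q:=e^{-\beta d(x,q)}\qquad(q\in Q).
\]
For a vertex $x$ of $T$, let $w(x)\in Q$ be the label of $p(x)$. Let $P$ be the complex whose simplices are the sets of labels $w(\sigma)$ of the simplices $\sigma$ of $T$. Then $w$ defines a simplicial map $f:M\to P$.

With probability at least $3/4$,
\begin{equation}\label{eq:event}
\frac1{8m}\le E_q\le\log(8m)\qquad\text{for all }q\in Q.
\end{equation}
Suppose that this holds. Comparing $w(x)$ with a point of $Q$ within distance $\rho$ of $x$, we find $\beta\,d(x,w(x))\le\beta\rho+2\log(8m)$. Hence
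\begin{equation}\label{eq:near}
d(x,w(x))\le2\rho\qquad\text{for all vertices }x.
\end{equation}

\textbf{Step 2: Count the simplices.}
In this step we do not condition on (\ref{eq:event}). If $d(x,y)\le r$, then
\[
e^{-\beta r}p(y)\le p(x)\le e^{\beta r}p(y).
\]
Lemma \ref{le:round} applies to these two bounds, with $\theta=e^{2\beta r}-1$.

First take $r=2\eta$, so that $\theta=e^4-1$, and write $S(y)$ for the set in the lemma. If $x$ is a vertex of $\sigma$ and $y\in B_\eta(x)$, then all vertices of $\sigma$ lie within distance $2\eta$ of $y$, so $w(\sigma)\subset S(y)$. By (\ref{eq:Croke}), each simplex of $P$ is therefore contained in $S(y)$ for a set of points $y$ of volume at least $c\eta^n$. Thus the number $|P|$ of simplices satisfies
\[
c\,\eta^n|P|\le\int_M\sum_{j=1}^{n+1}\binom{|S(y)|}{j}\,dy\le2\int_M\sum_{k=0}^{n+1}\binom{|S(y)|-1}{k}\,dy .
\]
By (\ref{eq:moment}), the last integrand has expectation at most $C$. We conclude that
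\begin{equation}\label{eq:EP}
\E|P|\le C\,v\,\beta^n .
\end{equation}

Next take $r=s$. Since $2\beta s\le1$, we have $\theta\le4\beta s$. A given $n$-simplex of $T$ then has $n+1$ different labels with probability at most $(4\beta s)^n$. If $J$ denotes the number of such simplices, (\ref{eq:tri}) gives
\begin{equation}\label{eq:EJ}
\E J\le C\,v\,s^{-n}(4\beta s)^n\le C\,v\,\beta^n .
\end{equation}

By Markov's inequality, each of $|P|$ and $J$ exceeds four times its expectation with probability at most $1/4$. We can thus fix an outcome for which (\ref{eq:event}) holds and $|P|+J\le Cv\log^n(2+v)$.

\textbf{Step 3: Map back.}
By (\ref{eq:near}), the endpoints of an edge of $P$ are at distance at most $4\rho+s\le5\rho=1/(2n)$. Lemma \ref{le:cone} extends the inclusion of the vertices to a map $\psi:P\to M$. For every $x\in M$,
\[
d(\psi f(x),x)\le\tfrac12+2\rho+s<1,
\]
so $\psi\circ f$ is homotopic to the identity.

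Finally, let $M$ be oriented, and push the fundamental cycle of $T$ forward by $f$. In the oriented chain complex of $P$, simplices with a repeated label are sent to zero. We obtain an integral cycle whose coefficients have absolute sum at most $J$. An ordering of $Q$ turns it into a singular cycle with the same bound, and its image under $\psi$ is a fundamental cycle of $M$.
\end{proof}

\begin{Corollary}\label{co:betti}
The Betti numbers of $M$ over any field, the numbers $\log|\tors H_k(M;\Z)|$, and the minimal number of generators of $\pi_1(M)$ are all at most $Cv\log^n(2+v)$.
\end{Corollary}

\begin{proof}
The homology of $M$ is a direct summand of that of $P$, and $\pi_1(M)$ is a quotient of $\pi_1(P)$. This gives the first and last bounds. The boundary matrices of $P$ have columns of length at most $\sqrt{n+1}$. By Hadamard's inequality their minors are at most $(n+1)^{|P|/2}$ in absolute value, and hence so is the order of the torsion of their cokernels.
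\end{proof}

\subsection{Manifolds with a lower bound on the systole}

Let $\sys(M)$ be the length of the shortest noncontractible loop in $M$.

\begin{Theorem}\label{th:sys}
Let $M$ be oriented and aspherical, and set $u:=\Vol(M)/\sys(M)^n$. Then for every field $\F$,
\[
\sum_kb_k(M;\F)\le C\,u\log^n(2+u).
\]
\end{Theorem}

\begin{proof}
We use Gromov's theorem on regular cycles \cite[\S 6.4]{Gr83}, of which \cite{Bu} gives a detailed proof. For every small $\delta>0$, it provides an oriented $n$-dimensional pseudomanifold $X$ with a piecewise Riemannian metric and a map $\pi:X\to M$ with the following properties:
\begin{itemize}
\item $\pi_*[X]=[M]$ and $\Vol(X)\le u+\delta$;
\item $\pi$ sends every loop of length less than $1$ to a contractible loop;
\item $\Vol B_r(x)\ge cr^n$ for all $x\in X$ and $\delta\le r\le1/2$.
\end{itemize}
Taking $r=1/2$ and $\delta$ small shows that $u\ge c$, so we may assume $\Vol(X)\le2u$.

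The proofs of (\ref{eq:near}) and (\ref{eq:EP}) use only a triangulation of small mesh and the lower volume bound for the radii $\rho/2$ and $\eta$. Here $\eta\ge c/\log(2+u)$, so they apply to $X$ once $\delta$ is small enough. We take a triangulation whose edges also have length at most $\rho$. We obtain a simplicial map $f:X\to P$ that satisfies (\ref{eq:near}), with $|P|\le Cu\log^n(2+u)$.

Define $\psi:P\to M$ as follows. Send each vertex $q$ to $\pi(q)$, and each edge to the image under $\pi$ of a shortest path between its endpoints. The boundary of a triangle corresponds to a loop in $X$ of length at most $15\rho<1$, so $\psi$ extends over the $2$-skeleton. It extends over $P$ because $M$ is aspherical.

Join each vertex $x$ of $X$ to $w(x)$ by a shortest path. An edge $xx'$, the two paths at its ends, and the path chosen from $w(x)$ to $w(x')$ form a loop of length at most $10\rho<1$. Hence $\psi\circ f$ is homotopic to $\pi$ on the $1$-skeleton, and by asphericity on all of $X$. In particular $\psi_*f_*[X]=[M]$.

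If $\alpha\in H^k(M;\F)$ is nonzero, Poincar\'e duality gives a class $\alpha'$ with
\[
0\ne\langle\alpha\cup\alpha',[M]\rangle=\langle\psi^*\alpha\cup\psi^*\alpha',f_*[X]\rangle .
\]
So $\psi^*$ is injective, and $\sum_k b_k(M;\F)\le|P|$.
\end{proof}

\subsection{The logarithmic factor is optimal}

\begin{Proposition}\label{pr:sharp}
For every $n\ge2$ there are closed oriented hyperbolic $n$-manifolds with $v\to\infty$ for which $\|M\|_\Z$, and the size of every complex $P$ as in Theorem \ref{th:complex}, are at least $c\,v\log^n(2+v)$. If $n$ is even, the same lower bound holds for the sum of the Betti numbers, also with $u$ in place of $v$.
\end{Proposition}

\begin{proof}
Congruence covers of a compact arithmetic hyperbolic manifold have volume $W\to\infty$ and $\sys=2\iota\ge c\log W$; see \cite{Gr96,Mu}. Hyperbolic volume growth gives $\iota\le C\log W$. Hence $v\to\infty$, $u=2^{-n}v$, and $v\log^n(2+v)\le CW$.

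Straight simplices in hyperbolic space have volume at most $C$. Straightening a fundamental cycle therefore gives $\|M\|_\Z\ge cW$. Similarly, $\psi$ is homotopic to a map that is straight on every simplex of $P$. This map is onto, since its composition with $f$ has degree one, and so $|P|\ge cW$. If $n$ is even, then $\sum_k b_k\ge|\chi(M)|=cW$ by the Chern--Gauss--Bonnet formula.
\end{proof}

\section{Embeddings of the universal cover}\label{se:cover}

We now drop the injectivity radius as well. Let $\Gamma=\pi_1(M)$, and let $\mu$ be a $\Gamma$-invariant Radon measure on $\tilde M$. We consider equivariant maps $\Phi$ from $\tilde M$ to the unit sphere of $L^2(\tilde M,\mu)$. The model is $x\mapsto\tilde K(x,t;\cdot)^{1/2}$, where $\tilde K$ is the heat kernel of $\tilde M$.

By a \emph{tower} we mean the covers $M_j=\tilde M/\Gamma_j$ that belong to a decreasing sequence of normal subgroups of finite index with trivial intersection.

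\begin{Theorem}\label{th:cover}
Let $M$ be oriented and aspherical, and let $\Phi$ be an equivariant $L$-Lipschitz map from $\tilde M$ to the unit sphere of $L^2(\tilde M,\mu)$, where $L>0$. Then
\[
\|M\|_{\mathcal F}\le C\,L^n\Vol(M).
\]
Moreover, every tower satisfies
\[
\limsup_{j\to\infty}\frac{\|M_j\|_\Z}{[\Gamma:\Gamma_j]}\le C\,L^n\Vol(M).
\]
\end{Theorem}

The argument follows that of (\ref{eq:EJ}). The labels are now elements of $\Gamma$, and asphericity takes the place of Lemma \ref{le:cone}.

\begin{proof}
\textbf{Step 1: Choose equivariant labels.}
Let $U\subset\tilde M$ be a Borel fundamental domain, and define weights on $Q=\Gamma$ by
\[
p(x)_\gamma:=\int_{\gamma U}\Phi(x)^2\,d\mu .
\]
They have total mass one and satisfy $p(\gamma x)_{\gamma\gamma'}=p(x)_{\gamma'}$. By the Cauchy--Schwarz inequality,
\[
\sum_\gamma|p(x)_\gamma-p(y)_\gamma|\le2L\,d(x,y).
\]
Take a triangulation $T$ as in (\ref{eq:tri}), with $s$ so small that $4nLs\le1$ and that the simplices of its lift $\tilde T$ also have diameter at most $s$. Let $x_0,\dots,x_n$ be the vertices of a simplex of $\tilde T$, and set $a=\min_ip(x_i)$ and $b=\max_ip(x_i)$. Then $\sum(b_\gamma-a_\gamma)\le2nLs$ and $\sum a_\gamma\ge1/2$. By Lemma \ref{le:round}, the labels $w(x_i)$ are pairwise different with probability at most $(4nLs)^n$.

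We need labels that take finitely many values. Fix $o\in\tilde M$, and let $w_R(x)$ minimize $E_\gamma/p(x)_\gamma$ among those $\gamma$ with $d(x,\gamma o)\le R$. There are finitely many orbits of vertices, so this is well defined for all vertices when $R$ is large. For each vertex, almost surely $w_R(x)=w(x)$ for all large $R$. We can therefore fix $R$ such that every $n$-simplex has pairwise different labels $w_R$ with probability at most $2(4nLs)^n$.

Let $\Omega=(0,\infty)^\Gamma$ carry the law of $E=(E_\gamma)$ and the shift action $(\gamma E)_{\gamma'}=E_{\gamma^{-1}\gamma'}$. Then
\begin{equation}\label{eq:equiv}
w_R(\gamma x,\gamma E)=\gamma\,w_R(x,E).
\end{equation}

\textbf{Step 2: Turn labels into chains.}
Let $\Sigma$ be the simplicial complex of all nonempty finite subsets of $\Gamma$. As $M$ is aspherical, $\Gamma$ is torsion-free, and so it acts freely on the simplices of $\Sigma$. Since $\tilde M$ is contractible, there is an equivariant continuous map $\Sigma\to\tilde M$. Combined with barycentric subdivision, it gives an equivariant chain map $\Psi$ from the oriented chains of $\Sigma$ to the singular chains of $\tilde M$. This map sends each $n$-simplex to a signed sum of $(n+1)!$ singular simplices.

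For almost every $E$, the labels $w_R$ define a simplicial map $\tilde T\to\Sigma$. On chains, it annihilates the simplices with a repeated label. Compose it with $\Psi$. The image of each simplex is then a measurable function of $E$ with finitely many values. We thus obtain a chain map
\[
\Theta:C_*(\tilde T)\to L^\infty(\Omega;\Z)\otimes_\Z C_*(\tilde M;\Z),
\]
which is equivariant for the diagonal action by (\ref{eq:equiv}).

The source of $\Theta$ is a free $\Z\Gamma$-resolution of $\Z$. Its target is a resolution of $L^\infty(\Omega;\Z)$, because $\tilde M$ is contractible. On $H_0$, the map $\Theta$ induces the inclusion of the constants. By the comparison theorem for resolutions, $\Theta$ is equivariantly chain homotopic to the standard inclusion of simplicial chains with constant coefficients. After passing to coinvariants, it therefore sends the fundamental cycle of $T$ to a parametrized fundamental cycle. By Step 1 and (\ref{eq:tri}), the norm of this cycle is at most
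\[
(n+1)!\cdot C\Vol(M)s^{-n}\cdot2(4nLs)^n\le C\,L^n\Vol(M).
\]

\textbf{Step 3: Pass to finite covers.}
The labels $w_R$ of a simplex with a vertex $x_0$ depend only on those $E_\gamma$ with $d(x_0,\gamma o)\le R+s$. For large $j$, the subgroup $\Gamma_j$ contains no $\gamma\neq1$ with $d(o,\gamma o)\le2(R+s)$. The indices that matter for one simplex then lie in different cosets of $\Gamma_j$.

Now let $E_\gamma$ be constant on the cosets of $\Gamma_j$, with independent exponential values on different cosets. The labels of each simplex have the same joint law as before, and almost every outcome gives a $\Gamma_j$-equivariant labeling. Choose an outcome for which the number of $n$-simplices of $\tilde T/\Gamma_j$ with pairwise different labels is at most its expectation. This number is at most $C[\Gamma:\Gamma_j]L^n\Vol(M)$.

Composing the labeling with $\Psi$ gives a $\Gamma_j$-equivariant chain map $C_*(\tilde T)\to C_*(\tilde M;\Z)$ that induces the identity on $H_0$. As in Step 2, it sends the fundamental cycle of $\tilde T/\Gamma_j$ to an integral fundamental cycle of $M_j$, whose norm is at most $C[\Gamma:\Gamma_j]L^n\Vol(M)$.
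\end{proof}

If $\Phi$ is of class $C^1$, we may apply the theorem with $L=1$ to smooth metrics slightly larger than the pull-back metric of $\Phi$. Both bounds then hold with $L^n\Vol(M)$ replaced by the volume of the pull-back metric. This is the quantity that is minimized in the spherical volume of \cite{BCG}.

Finally, we choose the kernel used in \cite{Gr82,BCG}. Recall that the volume entropy is
\[
h:=\lim_{r\to\infty}\frac1r\log\Vol B_r(o),\qquad B_r(o)\subset\tilde M .
\]

\begin{Corollary}\label{co:entropy}
Let $M$ be a closed oriented aspherical manifold with any Riemannian metric. Then $\|M\|_{\mathcal F}\le Ch^n\Vol(M)$, and
\[
|\chi(M)|\le\sum_kb_k^{(2)}(M)\le C\,h^n\Vol(M).
\]
Moreover, for every tower, every field $\F$ and every $k$,
\[
\limsup_{j\to\infty}\frac{b_k(M_j;\F)+\log|\tors H_k(M_j;\Z)|}{[\Gamma:\Gamma_j]}\le C\,h^n\Vol(M).
\]
In particular, all these quantities vanish if the infimum of $h^n\Vol(M)$ over all metrics is zero.
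\end{Corollary}

\begin{proof}
Let $\beta>h$, and let $\mu$ be the Riemannian measure. The function $u_x:=e^{-\beta d(x,\cdot)/2}$ belongs to $L^2(\tilde M)$, and $|u_x-u_y|\le(e^{\beta d(x,y)/2}-1)u_x$. So the equivariant map $\Phi(x):=u_x/\|u_x\|_2$ satisfies
\[
\|\Phi(x)-\Phi(y)\|_2\le2\bigl(e^{\beta d(x,y)/2}-1\bigr).
\]
Subdividing geodesics shows that $\Phi$ is $\beta$-Lipschitz. Apply Theorem \ref{th:cover} and let $\beta\downarrow h$. The remaining statements follow from (\ref{eq:PD}), (\ref{eq:Schmidt}) and Atiyah's formula $\chi(M)=\sum_k(-1)^kb_k^{(2)}(M)$.
\end{proof}

A Ricci curvature bound $\mathrm{Ric}\ge-(n-1)$ implies $h\le n-1$, so the corollary contains the inequality of \cite{Sa09}.

\end{document}
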